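# A counterexample to Amiot's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field of characteristic zero we construct a Hom-finite algebraic 2-Calabi–Yau triangulated category with a cluster-tilting object whose endomorphism algebra is not the Jacobian algebra of any quiver with potential. The quiver of this algebra has no loops or 2-cycles, and the category is the cluster category of a bimodule 3-Calabi–Yau dg algebra. This disproves Amiot's conjecture in both its algebraic and its categorical form.

## 1. Introduction

Let $\Gamma$ be a homologically smooth, bimodule 3-Calabi–Yau (CY) dg algebra in degrees $\le 0$, with $H^0\Gamma$ finite-dimensional. Amiot [Am1, §2] proved that its *cluster category*
$$\mathcal C(\Gamma)=\operatorname{per}\Gamma/\mathcal D_{\rm fd}(\Gamma)$$
is a Hom-finite, idempotent complete, algebraic 2-CY triangulated category. The image of $\Gamma$ is a cluster-tilting object with endomorphism algebra $H^0\Gamma$. The same holds for completed dg path algebras, with smoothness and the CY property taken in the topological sense [KY, §A.20].

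The main example is the completed Ginzburg dg algebra of a quiver with potential $(Q,W)$. Here $H^0\Gamma$ is the completed Jacobian algebra $\operatorname{Jac}(Q,W)$ of [DWZ], and the cluster category is written $\mathcal C_{Q,W}$.

Hanihara [Ha] describes cluster categories of formal dg algebras by concrete models. The central question of this kind is whether quivers with potential are a universal model in dimension two. A *2-CY-tilted algebra* is the endomorphism algebra of a basic cluster-tilting object in a Hom-finite 2-CY triangulated category.

**Amiot's conjecture** ([Am2, Question 2.20]; see [KL, To]). Let $k$ be algebraically closed of characteristic zero.

1. Every 2-CY-tilted algebra is Jacobian.
2. Every Hom-finite, idempotent complete, algebraic 2-CY triangulated category with a cluster-tilting object is triangle equivalent to $\mathcal C_{Q,W}$ for a Jacobi-finite $(Q,W)$.

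### Previous results

The conjecture holds in the acyclic case [KR], for the standard cluster-tilting objects attached to Coxeter group elements [BIRS, ART], and for certain quotient singularities [AIR]. Ladkani [La] showed that (1) fails in positive characteristic. His examples use closed one-forms that cannot be integrated, and these do not exist in characteristic zero.

The strongest positive result is due to Keller and Liu [KL]. Using Van den Bergh's structure theorem [VdB], they proved the conjecture for categories having a pseudocompact dg enhancement with a *right 2-CY structure*, that is, a nondegenerate class in dual cyclic homology. Tomonaga [To] removed the pseudocompactness assumption. He also obtained twisted Ginzburg models without any CY assumption.

It remained open whether the right CY structure is needed. Jasso and Muro [JM] found, in characteristic two, a triangulated CY structure that does not lift to any enhancement, although other CY structures on the same category do lift. Davison [Da] found CY algebras that do not come from potentials, but these are non-complete, infinite-dimensional group algebras.

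### New results

Throughout, $k$ is a field of characteristic zero.

**Theorem A.** *There is a completed dg path algebra $\Gamma$ of a finite quiver, concentrated in degrees $\le0$, topologically homologically smooth and bimodule 3-CY, such that $\Lambda=H^0\Gamma$ has the following properties.*

1. *$\Lambda$ is finite-dimensional, and its quiver has no loops or 2-cycles.*
2. *$\Lambda$ is not isomorphic to $\operatorname{Jac}(Q,W)$ for any quiver with potential $(Q,W)$.*

*In particular, $\Lambda$ is a 2-CY-tilted algebra that is not Jacobian.*

**Corollary B.** *Let $k$ be algebraically closed. No dg enhancement of the 2-CY category $\mathcal C(\Gamma)$ has a right 2-CY structure. Moreover, $\mathcal C(\Gamma)$ is not triangle equivalent to $\mathcal C_{Q,W}$ for any Jacobi-finite $(Q,W)$.*

*Proof.* Suppose that a category as in part (2) of the conjecture has an enhancement with a right 2-CY structure. By Tomonaga's form of the Keller–Liu theorem, the endomorphism algebra of every basic cluster-tilting object is then Jacobian [To, Introduction, "Calabi–Yau realization in characteristic zero"]. Theorem A excludes this for $\mathcal C(\Gamma)$. Every $\mathcal C_{Q,W}$ has such an enhancement [KL, Theorem 6.2.1]. ∎

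So both parts of the conjecture are false, and the extra hypothesis of Keller–Liu and Tomonaga cannot be dropped. Van den Bergh proved that complete CY algebras concentrated in degree zero come from potentials [VdB]. Theorem A shows that this does not extend to bimodule CY dg algebras in degrees $\le 0$.

### The method

We replace potentials by noncommutative one-forms that are closed only to high order along their zero locus. Section 2 shows that such forms still give bimodule 3-CY dg algebras. The model for this idea is Behrend's notion of an almost closed one-form [Be], together with the almost closed form of Pandharipande and Thomas whose zero scheme is not a critical locus [PT].

The main difficulty is to obstruct every possible potential while keeping the algebra finite-dimensional. We construct an algebra with three families of modules. The third family is an extension of the other two over their common intersection. A potential would vanish on the first two families, because their parameter algebras are graded. It would therefore vanish on the third family over the intersection. We use cyclic homology to arrange that it cannot vanish there.

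The example is very large. We make no claim about 2-cycles in its mutations.

## 2. Almost closed one-forms

### Conventions

Quivers are finite, and paths are composed from right to left. We write $\mathfrak m$ for the arrow ideal of a path algebra or free algebra, or of its completion. A hat denotes completion or closure.

A *potential* is a possibly infinite linear combination of cycles of positive length. We write $u\sim v$ if $u-v$ lies in the closed span of commutators, and we consider potentials up to $\sim$.

A *one-form* on $Q$ is an expression $\omega=\sum_{p\in Q_1}\omega_p\,dp$, where $\omega_p$ is a combination of paths from the target of $p$ to its source. The term $u\,dp$ has the same length as $up$. For a potential $w$, put $dw=\sum_p(\partial_pw)\,dp$, where $\partial_p$ is the cyclic derivative. Put
$$\mu(\omega)=\sum_p[p,\omega_p],\qquad I(\omega)=(\omega_p)_{p\in Q_1},\qquad \Lambda(\omega)=\widehat{kQ}/\widehat{I(\omega)}.$$
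Then $\mu(dw)=0$, and $\operatorname{Jac}(Q,W)=\Lambda(dW)$ for a potential $W\in\mathfrak m^2$.

For an arbitrary algebra $A$, a one-form is an element of $\Omega^1A/[A,\Omega^1A]$, and $\mu(u\,dv)=[v,u]$. For free algebras the two definitions agree.

We use two standard identities.

* **Euler's identity.** If $w$ is homogeneous of length $e$, then $ew\sim\sum_p p\,\partial_pw$.
* **Chain rule.** Let $\rho:\widehat{kQ}\to M_n(\widehat{kQ'})$ be a continuous homomorphism sending vertex idempotents to matrices over the vertex algebra. Then $d\operatorname{tr}\rho(w)=\sum_p\operatorname{tr}\big(\rho(\partial_pw)\,d\rho(p)\big)$. In particular, the cyclic derivatives of $\operatorname{tr}\rho(w)$ lie in the closed ideal generated by the entries of the $\rho(\partial_pw)$.

Suppose that each arrow $p$ has a parity $|p|\in\mathbb Z/2$. The *double cover* $\widetilde Q$ has vertex set $Q_0\times\mathbb Z/2$, and an arrow $p:i\to j$ has the two lifts $(i,\epsilon)\to(j,\epsilon+|p|)$. Sending a path to the sum of its two lifts defines an algebra homomorphism $u\mapsto\widetilde u$.

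### The dg algebra of an almost closed form

**Theorem 2.1.** *Let $\omega$ be a one-form with coefficients in $\mathfrak m\subset kQ$, and suppose that*
$$\mu(\omega)\in I(\omega)^4 .$$
*Then there is a completed dg path algebra $\Gamma$ in degrees $\le0$ that is topologically homologically smooth and bimodule 3-CY, with $H^0\Gamma=\Lambda(\omega)$.*

*Proof.* **Construction.** Put $I=I(\omega)$ and $k_0=k^{Q_0}$. Let $V$ be spanned by the arrows $p$ in degree $0$, reverse arrows $p^*$ in degree $-1$, and a loop $t_i$ in degree $-2$ at each vertex. Let $\Gamma_0=T_{k_0}V$ and $t=\sum t_i$. Define $\delta p=0$ and $\delta p^*=\omega_p$, and let $\mathfrak a=I\oplus\Gamma_0^{<0}$.

Write $\mu(\omega)$ as a sum of products $u_1u_2u_3u_4$ with $u_j\in I$, and replace each $u_1$ by a preimage under $\delta$. This gives $\kappa\in\mathfrak a^4$ of degree $-1$ with $\delta\kappa=\mu(\omega)$. We may take $\kappa$ to be a combination of cycles. Set
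$$\delta t=\sum_p[p,p^*]-\kappa .$$
Then $\delta^2=0$, and $\mathfrak a$ is a dg ideal with $H^0\mathfrak a=0$. Let $\Gamma$ be the completion of $\Gamma_0$ by path length. Then $H^0\Gamma=\Lambda(\omega)$.

**A Hochschild cycle.** Graded right ideals in a graded path algebra are projective. Over a dg algebra in degrees $\le0$, a bounded above dg module that is projective as a graded module is K-flat. Hence
$$\mathfrak a^3\simeq\mathfrak a\otimes^{\mathbf L}_{\Gamma_0}\mathfrak a\otimes^{\mathbf L}_{\Gamma_0}\mathfrak a ,$$
so $\mathfrak a^3$ has cohomology only in degrees $\le-3$.

Consider the standard bimodule resolution
$$\mathbf P=\operatorname{cone}\big(\Gamma_0\otimes_{k_0}V\otimes_{k_0}\Gamma_0\to\Gamma_0\otimes_{k_0}\Gamma_0\big)$$
of $\Gamma_0$. It has finitely many generators, in degrees $0,\dots,-3$. For a bimodule $X$ put $C(X)=X\otimes_{\Gamma_0^e}\mathbf P$. The complex $C(\mathfrak a^3)$ has a finite filtration whose factors are summands of $\mathfrak a^3[j]$ with $j\ge0$. Thus $H^{-2}C(\mathfrak a^3)=0$.

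Let $\eta_0=\sum_i e_i\otimes t_i\in C^{-3}(\Gamma_0)$. Up to sign, its boundary is the cyclic differential of $\delta t$. The cyclic differential kills commutators and $\kappa\in\mathfrak a^4$, so this boundary is a cycle in $C^{-2}(\mathfrak a^3)$. Hence there is $\eta_1\in C^{-3}(\mathfrak a^3)$ such that $\eta=\eta_0-\eta_1$ is a cycle. It defines a morphism of dg bimodules
$$\Phi:\operatorname{Hom}_{\Gamma_0^e}(\mathbf P,\Gamma_0^e)[3]\longrightarrow\mathbf P .$$

**Nondegeneracy.** Apply $k_0\otimes_{\Gamma_0}-\otimes_{\Gamma_0}k_0$ to $\Phi$. On cohomology we obtain maps
$$\operatorname{Ext}^j_{\Gamma_0}(k_0,k_0)\to D\operatorname{Ext}^{3-j}_{\Gamma_0}(k_0,k_0),$$
where $D$ is the $k$-dual. By naturality in the modules, they are given by the pairing $(u,v)\mapsto\pm\lambda(vu)$, where $\lambda$ is the image of the identity. The functional $\lambda$ is the image of $\eta$ in $C(k_0)$. Since $\mathfrak a$ acts as zero on $k_0$, it is evaluation at $t$.

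The algebra $\operatorname{Ext}^*_{\Gamma_0}(k_0,k_0)$ is the cohomology of $E=k_0\oplus D(V[1])$, with differential and product dual to the linear and quadratic parts of $\delta$. Since $\delta t$ has no linear part, our pairing is a pairing of complexes on $E$. It pairs $E^0$ perfectly with $E^3$. It pairs $E^1$ perfectly with $E^2$, because the quadratic part of $\delta t$ is $\sum[p,p^*]$. It is therefore perfect on cohomology. So $\Phi$ is a quasi-isomorphism modulo the arrow ideal of $\Gamma_0^e$.

Now complete. The completion of $\mathbf P$ is a finite resolution of $\Gamma$, so $\Gamma$ is topologically smooth. Filter the completed cone of $\Phi$ by powers of the arrow ideal. The associated graded complex is acyclic by the Künneth formula over $k_0^e$. The filtration is complete, so the cone is acyclic. Hence $\Gamma$ is bimodule 3-CY. ∎

## 3. Input from cyclic homology

Let $S:HC_{j+2}\to HC_j$ be Connes' periodicity operator. Recall that $HC_0(A)=A/[A,A]$, and that $HC_1(A)$ is the space of one-forms killed by $\mu$, modulo $dA$.

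Let $A=F/\mathfrak j$ with $F$ a free algebra. Quillen and Cuntz–Quillen [Qu, CQ1] compute $HC_*(A)$ and $S$ from the $\mathfrak j$-adic tower of the two-periodic complex $F\rightleftarrows\Omega^1F/[F,\Omega^1F]$. We use the following part of their result.

* **(CQ0)** A class in $HC_0(A)$ in the image of $S^j$ is represented by some $f\in F$ whose cyclic derivatives all lie in $\mathfrak j^j$.
* **(CQ1)** A class in $HC_1(A)$ in the image of $S^j$ is represented by a one-form $\alpha$ on $F$ with $\mu(\alpha)\in\mathfrak j^{j+1}$.

In this section, an *Artin algebra* means a finite-dimensional commutative local algebra with residue field $k$.

**Lemma 3.1.** *For every $N$ there is an Artin algebra $A$ such that the image of $S^N:HC_{2N}(A)\to A$ contains a nonzero element of the maximal ideal.*

*Proof.* In this proof $\Omega$ denotes Kähler forms.

**Step 1.** *Every Artin algebra $A$ embeds in an Artin algebra $A'$ such that $da=0$ in $\Omega^1_{A'}$ for all $a\in A$.*

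We start from an example of the type found by Reiffen [Re]. Let
$$\phi=x^5+y^5+x^2y^2,\qquad B=k[x,y]/\big((\phi_x,\phi_y)+(x,y)^6\big).$$
Consider the functional with values $2,2,-5$ on $x^5,y^5,x^2y^2$, and value zero on all other monomials. It kills the defining ideal and takes the value $-1$ on $\phi$. Thus $\phi\ne0$ in $B$, while $d\phi=0$.

In $B^{\otimes e}$, the sum of the $e$ copies of $\phi$ has zero differential and nonzero $e$-th power. So for arbitrarily large $q$, the algebra $k[\xi]/(\xi^q)$ embeds in an Artin algebra $B_q$ in which $d\xi=0$.

For suitable $q$ and $g$, the algebra $A$ is a quotient of $A_0=(k[\xi]/(\xi^q))^{\otimes g}$. Since $A_0$ is self-injective, the inclusion $A_0\to B_q^{\otimes g}$ splits as a map of $A_0$-modules. Hence $A'=A\otimes_{A_0}B_q^{\otimes g}$ has the required properties.

**Step 2.** Let $(P,\delta)\to A$ be a resolution by a free graded-commutative dg algebra in nonnegative homological degrees. Write $\Omega^i_{P,j}$ for the $i$-forms of internal degree $j$. The cyclic homology of $A$, with its operator $S$, is that of the mixed complex $(\Omega^\bullet_P,\delta,d)$, where $\Omega^i_{P,j}$ has degree $i+j$ [BV].

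It therefore suffices to find, for each $N$, an algebra $A$ and forms $f_i\in\Omega^i_{P,i}$ for $0\le i\le N$ such that
$$df_i+\delta f_{i+1}=0\qquad(0\le i<N),$$
and such that $f_0$ maps to a nonzero element of the maximal ideal. For $N=0$ this is trivial.

Suppose such data are given for $N$. Then $df_N$ is a $\delta$-cycle in $\Omega^{N+1}_{P,N}$. Choose $A\subset A'$ as in Step 1, and lift the inclusion to resolutions $P\to P'$. Let $\psi:\Omega^1_P\to\Omega^1_{P'}$ be the induced $P$-linear chain map.

For each generator $v$ of $P$ of degree zero, $\psi(dv)$ vanishes in $H_0\Omega^1_{P'}=\Omega^1_{A'}$. Write $\psi(dv)=\delta\theta_v$. Define a $P$-linear homotopy by $dv\mapsto\theta_v$ for these $v$, and by $dv\mapsto0$ for the other generators. It shows that $\psi$ is homotopic to a chain map $\psi'$ that kills $dv$ for all generators $v$ of degree zero.

In characteristic zero, exterior powers are natural summands of tensor powers. Hence $\bigwedge^{N+1}\psi$ and $\bigwedge^{N+1}\psi'$ are homotopic. Each monomial in $\Omega^{N+1}_{P,N}$ contains a factor $dv$ with $v$ of degree zero, so $\bigwedge^{N+1}\psi'$ kills $df_N$. Thus $df_N$ becomes a boundary in $\Omega^{N+1}_{P'}$, which gives $f_{N+1}$. The image of $f_0$ remains nonzero in $A'$. ∎

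For an ideal $L\subset\mathfrak m$ in a free algebra $R$, put $L^+=k\oplus L$. The next lemma is a uniform version of the excision argument of Wodzicki [Wo] and Cuntz–Quillen [CQ2]. We need a bound independent of $R$ and $L$, so we include the proof.

**Lemma 3.2.** *For $j\ge2$, the map $HH_j\big((L^{2^{j+2}})^+\big)\to HH_j(L^+)$ is zero.*

*Proof.* Let $\operatorname{Bar}(L)=\bigoplus_{i\ge1}L^{\otimes i}$, with the bar differential. The right $R$-module $L^2$ is free, so multiplication $L\otimes L\to L^2$ has a right $R$-linear section. Applying this section to the first tensor factor gives a null-homotopy of the inclusion
$$\operatorname{Bar}(L^2)\to\operatorname{Bar}(L).\tag{3.1}$$

Let $C(R,L)=\bigoplus_{i\ge0}L\otimes R^{\otimes i}$ be the Hochschild complex of $R$ with coefficients in $L$. Its homology vanishes in degrees $\ge2$, since $R$ is free.

Let $\mathcal F_p$ be the subcomplex spanned by the tensors $u\otimes v_1\otimes\dots\otimes v_i$ with $v_1,\dots,v_{i-p}\in L$. Then $\mathcal F_0=C(L,L)$, and every chain of degree $i$ lies in $\mathcal F_i$. For $p\ge1$ we have, up to shift,
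$$\mathcal F_p/\mathcal F_{p-1}\cong\operatorname{Bar}(L)\otimes(R/L)\otimes R^{\otimes(p-1)},$$
with the differential acting on the first factor only.

By (3.1), passing from $L^2$ to $L$ lowers by one the filtration of any homology class of $C(R,L^2)/C(L^2,L^2)$. So $j+1$ such passages kill $H_{j+1}$ of the quotient complex. This group surjects onto $H_j$ of the subcomplex $\mathcal F_0$, so the same passages kill $H_j\mathcal F_0$.

Finally, the reduced Hochschild complex of $L^+$ has subcomplex $C(L,L)$ and quotient $\operatorname{Bar}(L)$. One more use of (3.1) proves the lemma. ∎

By Connes' exact sequence, the obstruction to lifting a class from $HC_{2i-1}$ to $HC_{2i+1}$ lies in $HH_{2i}$. Apply Lemma 3.2 successively for $j=2,4,\dots,14$. We obtain an absolute constant $m\ge3$ such that, for every ideal $K\subset\mathfrak m$ in a free algebra,
$$\operatorname{im}\big(HC_1((K^m)^+)\to HC_1((K^3)^+)\big)\subset\operatorname{im}S^7.\tag{3.2}$$
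Fix $N=2m$.

### The function $f$

Take $A$ as in Lemma 3.1 for this $N$. Write it as a quotient of $k[\xi_1,\dots,\xi_g]$ with the $\xi_s$ in the maximal ideal. Put
$$A_1=A\otimes_{k[\xi]}k[x_1,\dots,x_g],\qquad \xi_s=x_s^2.$$
Then $A$ embeds in $A_1$. Define
$$R=k\langle x_1,\dots,x_g\rangle,\qquad K=\ker(R\to A_1),$$
and declare the $x_s$ to be odd. The ideal $K$ is homogeneous for parity and lies in $\mathfrak m^2$. It contains all commutators and a power of $\mathfrak m$.

Call $u\in\mathfrak m\subset R$ **deep** if
$$u\text{ is even},\qquad u\notin K,\qquad \partial_{x_s}u\in K^N\ \text{ for all }s.$$
Deep elements exist. To find one, apply (CQ0) to the image in $A_1$ of the element given by Lemma 3.1, and take the even part.

Let $\operatorname{ord}u$ be the largest $e$ with $u\in\mathfrak m^e$. The orders of deep elements are bounded, because $K$ contains a power of $\mathfrak m$.

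**Fix a deep element $f$ of maximal order.**

We have $\operatorname{ord}f\ge3$. Indeed, by Euler's identity the components of degree $\le2$ of a deep element are sums of commutators, and they can be discarded.

### The one-form $\alpha$

**Proposition 3.3.** *There are odd elements $r_1,\dots,r_h\in K$ and a one-form $\alpha=\sum_j\alpha_j\,dz_j$ on $T=k\langle z_1,\dots,z_h\rangle$ with the following properties. Each $\alpha_j$ is a combination of monomials of odd degree. If $\pi:T\to R$ is defined by $\pi(z_j)=r_j$, then*
$$\mu(\alpha)\in(\ker\pi)^8,\qquad \sum_j\pi(\alpha_j)\,dr_j=df.\tag{3.3}$$

*Proof.* For $u,v\in K^m$ we have $uv\,dx_s=u\,d(vx_s)-x_su\,dv$. The coefficients of $df$ lie in $K^{2m}$, so $df$ is the image of a one-form $\theta$ on $(K^m)^+$. Moreover $\mu(\theta)=\mu(df)=0$.

Write $(K^3)^+=F/\mathfrak j$, where $F$ is free and its generators map into $K^3$. By (3.2) and (CQ1), the class of $\theta$ is represented by a one-form $\beta$ on $F$ with $\mu(\beta)\in\mathfrak j^8$. After subtracting an exact form, $\beta$ maps to $df$. Only finitely many generators of $F$ occur in $\beta$ and in an expression of $\mu(\beta)$ as an element of $\mathfrak j^8$.

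Every element of $K^3$ is a polynomial in odd elements of $K$. Indeed, it is a sum of terms $uvu'$, where $u,u'\in K$ are homogeneous for parity and $v$ is a nonconstant monomial. An odd term is itself an odd element of $K$. An even term becomes a product of two odd elements of $K$ when cut either just before or just after the first letter of $v$.

Hence, on the subalgebra generated by the finitely many relevant generators, $F\to R$ factors through some $\pi:T\to R$ as in the statement. The image of $\beta$ satisfies (3.3). Declare the $z_j$ odd. Then $\pi$ preserves parity and $f$ is even, so the even part of this form still satisfies (3.3). Its coefficients are odd. ∎

In particular, the $\alpha_j$ have no constant terms.

## 4. A finite-dimensional Jacobian algebra with a trace to $R$

Choose $M\ge\operatorname{ord}f$ with $\mathfrak m^M\subset K^N$ in $R$, and put $n=2M+2$. Let $\Delta$ be the quiver with vertices $1,\dots,n$ and arrows
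$$a_l:l\to l+1,\qquad b_{l,s}:l+1\to l\qquad(1\le l<n,\ 1\le s\le g).$$
The $a_l$ are even and the $b_{l,s}$ are odd. Put $a=\sum_la_l$, $b_s=\sum_lb_{l,s}$ and $X_s=b_sa-ab_s$. We use the potential
$$U=\tfrac12\sum_sX_s^2\ \sim\ \sum_s\big((b_sa)^2-b_s^2a^2\big),$$
which is of Yang–Mills type (compare [CD]). Its cyclic derivatives are
$$\partial_{b_{l,s}}U=e_{l+1}[a,X_s]e_l,\qquad \partial_{a_l}U=\sum_se_l[X_s,b_s]e_{l+1}.$$
Let $J\subset\widehat{k\Delta}$ be the closed ideal they generate. It is homogeneous and lies in $\mathfrak m^3$.

**Lemma 4.1.** *For every potential $G\in\mathfrak m^5$, the algebra $\operatorname{Jac}(\Delta,U+G)$ is finite-dimensional.*

*Proof.* First work in $H=k\Delta/I(dU)$. There $X_s$ commutes with $a$, so
$$b_sa^\ell=a^\ell b_s+\ell a^{\ell-1}X_s.\tag{4.1}$$
Say that $v\in H$ has *type* $(i,\ell)$ if $v\in e_iH$ and $a^\ell v=0$, where $\ell\ge0$ and $e_0=0$. Let $H_q$ be the span of all $a^jv$, where $j\ge 0$ and $v$ has a type $(i,\ell)$ with $2i+\ell\le q$.

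Let $v\neq0$ have type $(i,\ell)$, so that $\ell\ge1$. By (4.1), $b_sv$ has type $(i-1,\ell+1)$, and $\ell X_sv+ab_sv$ has type $(i,\ell-1)$. Thus both $b_sv$ and $X_sv$ lie in $H_{2i+\ell-1}$. Using (4.1) again, we get $b_sH_q\subset H_{q-1}$.

We also have $aH_q\subset H_q$, $1\in H_{3n}$ and $H_2=0$. Hence every path containing $3n$ arrows of type $b$ vanishes in $H$. The remaining paths have bounded length, so $\mathfrak m^L\subset J$ for some $L$.

The relations of $U+G$ differ from the cubic relations of $U$ by terms of greater length. Therefore $\mathfrak m^L$ lies in the sum of $\mathfrak m^{L+1}$ and the Jacobian ideal of $U+G$. Iterating shows that $\mathfrak m^L$ lies in the closure of that ideal. ∎

**Lemma 4.2.** *Let $G\in\mathfrak m^5$ be a potential, and let $J'$ be the closed Jacobian ideal of $U+G$. Let $w$ be a potential whose cyclic derivatives all lie in $J'$. Then there is $\gamma\in k$ such that:*

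1. *$w\sim\gamma U$ modulo $\mathfrak m^5$;*
2. *the cyclic derivatives of $w-\gamma(U+G)$ lie in the closure of $\mathfrak mJ'+J'\mathfrak m$.*

*Statement (1) also holds for $(\widetilde\Delta,\widetilde U)$, with $G=0$.*

*Proof.* Since $J'\subset\mathfrak m^3$, the potential $w$ has no terms of length less than four. Let $w^{(4)}$ be its quartic part. Modulo the closure of $\mathfrak mJ'+J'\mathfrak m$, the derivative $\partial_pw$ is a linear combination of the $\partial_q(U+G)$ with $q$ parallel to $p$.

No other arrow is parallel to $a_l$, so $\partial_{a_l}w^{(4)}=\gamma_l\,\partial_{a_l}U$ for some scalar $\gamma_l$. Hence every cyclic word containing $a_l$ has coefficient in $w^{(4)}$ equal to $\gamma_l$ times its coefficient in $U$. The word $b_{l,s}b_{l+1,s}a_{l+1}a_l$ occurs in $U$, so $\gamma_l=\gamma_{l+1}$. Every cycle contains some $a_l$, which proves (1).

The same argument applies to the cover. There the lift of $(b_{l,s}a_l)^2$ occurs in $\widetilde U$ and contains both lifts of $a_l$, so again all the scalars agree.

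The cubic elements $\partial_qU$, for $q$ parallel to $p$, are linearly independent. The derivatives of $w-\gamma(U+G)$ have no cubic terms. Together these facts give (2). ∎

Define $\iota:R\to e_1(k\Delta)e_1$ by $\iota(x_s)=b_{1,s}a_1$. This homomorphism preserves parity and sends degree $e$ to length $2e$.

**Lemma 4.3.** *There are continuous linear maps, both denoted $\tau$, from $\widehat{k\Delta}$ to $\widehat R$ and from one-forms on $\widehat{k\Delta}$ to one-forms on $\widehat R$, with the following properties.*

1. *$\tau$ commutes with $d$ and respects $\sim$. It sends length $2e$ to degree $e$ and kills odd lengths.*
2. *$\tau\iota(u)=u$ for $u\in R$.*
3. *Let $L$ be an ideal of $R$. Then $\tau$ sends the closed ideal generated by $\iota(L)$ into $\widehat L$. The same holds for the coefficients of one-forms.*
4. *$\tau$ sends elements of $J$, and one-forms with coefficients in $J$, to series all of whose terms have degree greater than $M$.*

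*Proof.* For $1\le i\le M+2$ define a homomorphism $\nu_i:\widehat{k\Delta}\to M_n(\widehat R)$, not necessarily unital, as follows. For $l<i$ it kills $e_l$, $a_l$ and $b_{l,s}$. For $l\ge i$ it is given in matrix units by
$$e_l\mapsto E_{ll},\qquad a_l\mapsto E_{l+1,l},\qquad b_{l,s}\mapsto(l-i+1)\,x_sE_{l,l+1}.$$
Put
$$\tau=\sum_{i=1}^{M+2}(-1)^{i-1}\binom{M+1}{i-1}\operatorname{tr}\nu_i,$$
where $\operatorname{tr}\nu_i(u\,dp)=\operatorname{tr}\big(\nu_i(u)\,d\nu_i(p)\big)$. Property (1) follows from the definitions and the chain rule. Properties (2) and (3) hold because $\nu_1\iota(u)=uE_{11}$, while $\nu_i\iota=0$ for $i>1$.

For $i\le l<n$ we have $\nu_i(X_se_l)=x_sE_{ll}$. Hence $\nu_i(\partial_pU)=0$ whenever the arrow $p$ is not incident to the vertex $n$. To prove (4), it remains to consider cycles through $n$, and terms $u\,dp$ for which $up$ is such a cycle.

Suppose such a cycle has length $2e\le2M$. Then it visits only vertices $\ge n-M=M+2$. Its image under $\operatorname{tr}\nu_i$ is therefore a fixed monomial times a polynomial in $i$ of degree at most $M$. The $(M+1)$-st finite difference defining $\tau$ kills this polynomial. ∎

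From now on we omit $\iota$, and regard $f$ and the $r_j$ as elements of $k\Delta$. Let $J_f$ be the closed Jacobian ideal of $2U+f$. All terms of $f$ have length at least six, so Lemmas 4.1 and 4.2 apply with $G=f/2$.

## 5. The algebra

### Three one-forms

Let $\Delta^\sharp$ be obtained from $\Delta$ by adding odd loops $y_j,z_j$ for $1\le j\le h$ at the vertex $1$. Define one-forms on $\Delta^\sharp$ by
$$\omega^1=d\Big(U+\sum_jy_jz_j\Big)+\alpha,\qquad \omega^2=d\Big(U+\sum_jy_j(z_j-2r_j)\Big),\qquad \omega^3=\omega^1+\omega^2 .$$
The coefficients of $dy_j$ and $dz_j$ in $\omega^i$ can be solved for the loops. This gives retractions $\sigma_i:k\Delta^\sharp\to k\Delta$:

| $i$ | $\omega^i_{y_j}$ | $\omega^i_{z_j}$ | $\sigma_i(z_j)$ | $\sigma_i(y_j)$ |
|---|---|---|---|---|
| 1 | $z_j$ | $y_j+\alpha_j$ | $0$ | $0$ |
| 2 | $z_j-2r_j$ | $y_j$ | $2r_j$ | $0$ |
| 3 | $2(z_j-r_j)$ | $2y_j+\alpha_j$ | $r_j$ | $-\pi(\alpha_j)/2$ |

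Let $p$ be an arrow of $\Delta$. Then $\sigma_1(\omega^1_p)=\sigma_2(\omega^2_p)=\partial_pU$. The element $\omega^3_p$ is the coefficient of $dp$ in $2\,dU-2\sum_j y_j\,dr_j$, so (3.3) gives $\sigma_3(\omega_p^3)=\partial_p(2U+f)$. Hence the $\sigma_i$ induce isomorphisms
$$\Lambda(\omega^1)\cong\widehat{k\Delta}/J,\qquad\Lambda(\omega^2)\cong\widehat{k\Delta}/J,\qquad\Lambda(\omega^3)\cong\widehat{k\Delta}/J_f.\tag{5.1}$$
All three algebras are finite-dimensional by Lemma 4.1.

### Gluing

The following construction is modelled on the deformed CY completion [Ke] of $k\Delta^\sharp\otimes kA_2$.

Take two copies of $\Delta^\sharp$, called *layers*. For $u\in k\Delta^\sharp$, write $u'$ and $u''$ for its copies in the first and second layer. Form a quiver $Q$ by adding two kinds of *cross arrows*:

* an even arrow $c_l:l'\to l''$ for every vertex $l$;
* an arrow $p^\dagger:j''\to i'$, with the parity of $p$, for every arrow $p:i\to j$ of $\Delta^\sharp$.

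Put $c=\sum_l c_l$ and
$$\omega=(\omega^1)'+(\omega^2)''+d\Big(\sum_pp^\dagger(p''c-cp')\Big).$$
The coefficients of $\omega$ are
$$\begin{aligned}\omega_{p'}&=(\omega^1_p)'-p^\dagger c,&\qquad \omega_{p''}&=(\omega^2_p)''+cp^\dagger,\\ \omega_{p^\dagger}&=p''c-cp',&\qquad \textstyle\sum_l\omega_{c_l}&=\textstyle\sum_p(p^\dagger p''-p'p^\dagger).\end{aligned}\tag{5.2}$$
They all lie in $\mathfrak m\subset kQ$, and $\omega_q$ has the parity of $q$.

**Proposition 5.1.** *We have $\mu(\omega)\in I(\omega)^4$, and $\Lambda(\omega)$ is finite-dimensional.*

*Proof.* Work modulo $I(\omega)$. Then $cu'=u''c$ for all $u\in k\Delta^\sharp$. Moreover
$$c(\omega_p^1)'=cp^\dagger c=-(\omega^2_p)''c,$$
so $c(\omega^3_p)'=0=(\omega_p^3)''c$. For arrows $p,q$ and any $u$, it follows that
$$(\omega^1_p\,u\,\omega^3_q)'=p^\dagger u''c\,(\omega^3_q)'=0,\qquad(\omega^3_q\,u\,\omega^2_p)''=-(\omega^3_q)''c\,u'p^\dagger=0 .$$
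Thus
$$\big(I(\omega^1)I(\omega^3)\big)'\subset I(\omega),\qquad\big(I(\omega^3)I(\omega^2)\big)''\subset I(\omega).\tag{5.3}$$

An element of $\ker\pi\subset k\langle z_1,\dots,z_h\rangle$ vanishes both at $z=0$ and at $z=r$. So it lies in $I(\omega^1)\cap I(\omega^3)$. By (5.3), $((\ker\pi)^2)'\subset I(\omega)$. Since $\mu$ kills exact forms, (3.3) gives
$$\mu(\omega)=\mu(\alpha)'\in((\ker\pi)^8)'\subset I(\omega)^4 .$$

By (5.1) and (5.3), all sufficiently long paths inside one layer vanish in $\Lambda(\omega)$. A path with at least two cross arrows contains a subpath that can be rewritten by one of the rules
$$p^\dagger u''c=(\omega^1_pu)',\qquad cu'p^\dagger=-(u\omega^2_p)''.$$
Each rewriting removes two cross arrows and lowers the length by at most one. So a path of length $\ell$ equals a combination of paths of length at least $\ell/2$, each with at most one cross arrow. For large $\ell$ these all vanish. ∎

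Let $\widetilde\omega$ be the one-form on the double cover $\widetilde Q$ whose coefficients are the lifts of those of $\omega$. Our algebra is
$$\Lambda=\Lambda(\widetilde\omega).$$

**Corollary 5.2.** *We have $\mu(\widetilde\omega)\in I(\widetilde\omega)^4$. The algebra $\Lambda$ is finite-dimensional, and its quiver has no loops or 2-cycles.*

*Proof.* The first two assertions follow by lifting Proposition 5.1.

By (5.2) and the table, the lifts of the loops $y_j',z_j',y_j'',z_j''$ lie in the square of the radical of $\Lambda$. The remaining arrows of $Q$ include no loops. The only 2-cycles they form are the copies of $b_{l,s}a_l$ and the cycles $y_j^\dagger c_1$ and $z_j^\dagger c_1$. These are all odd, so they do not lift to cycles. ∎

## 6. The obstruction

Define $\rho_1:\widehat{kQ}\to\widehat{k\Delta}$ by $u'\mapsto\sigma_1(u)$, killing the second layer and all cross arrows. Define $\rho_2$ by $u''\mapsto\sigma_2(u)$, killing the first layer and all cross arrows. Both homomorphisms send $I(\omega)$ into $J$.

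**Proposition 6.1.** *Let $w$ be a potential on $Q$ whose cyclic derivatives all lie in $\widehat{I(\omega)}$. Then the potential $\rho_1(w)$ has zero quartic part.*

*Proof.* Put $I=\widehat{I(\omega)}$, and put $w_i=\rho_i(w)$ for $i=1,2$. By the chain rule, the cyclic derivatives of $w_i$ lie in $J$. By Lemma 4.2, the quartic part of $w_i$ is $\gamma_iU$ for some scalar $\gamma_i$. We must show that $\gamma_1=0$.

**Step 1: $\gamma_1=\gamma_2$.** Each of $a_2'$, $a_2''$ and $a_2^\dagger$ is the only arrow with its source and target. So for each of these arrows $q$ there is a scalar $\lambda_q$ with
$$\partial_qw\equiv\lambda_q\,\omega_q\quad\text{modulo the closure of }\mathfrak mI+I\mathfrak m.\tag{6.1}$$
The only linear terms in the relations (5.2) are loops. Hence every quadratic term of an element of $\mathfrak mI+I\mathfrak m$ contains a loop.

We can therefore read off from (6.1) the coefficient in $w$ of the cycle $a_2^\dagger c_3a_2'$. It equals both $-\lambda_{a_2'}$ and $-\lambda_{a_2^\dagger}$. Likewise, the coefficient of $a_2^\dagger a_2''c_2$ equals both $\lambda_{a_2''}$ and $\lambda_{a_2^\dagger}$. Thus $\lambda_{a_2'}=\lambda_{a_2''}$.

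Apply $\rho_1$ to (6.1) for $q=a_2'$, and $\rho_2$ to (6.1) for $q=a_2''$. The $r_j$ do not involve $a_2$, so we obtain
$$\partial_{a_2}w_1\equiv\lambda_{a_2'}\partial_{a_2}U,\qquad\partial_{a_2}w_2\equiv\lambda_{a_2''}\partial_{a_2}U\pmod{\mathfrak m^4}.$$
Hence $\gamma_1=\gamma_2$. Call this scalar $\gamma$.

**Step 2: a third family.** Define $\rho_3:\widehat{kQ}\to M_2(\widehat{k\Delta})$ by
$$u'\mapsto\sigma_3(u)E_{11},\qquad u''\mapsto\sigma_3(u)E_{22},\qquad c_l\mapsto e_lE_{21},\qquad p^\dagger\mapsto\sigma_3(\omega^1_p)E_{12}.$$
This is continuous, because all arrows other than the $c_l$ map into $M_2(\mathfrak m)$ and no path contains two consecutive arrows $c_l$.

By (5.2), $\rho_3$ kills $\omega_{p'}$ and $\omega_{p^\dagger}$. It sends $\omega_{p''}$ to $\sigma_3(\omega^3_p)E_{22}$. It sends $\sum_l\omega_{c_l}$ to $-\pi(\mu(\alpha))E_{12}$, which is zero by (3.3). Hence $\rho_3(I)\subset M_2(J_f)$. By the chain rule, the potential
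$$w_3=\operatorname{tr}\rho_3(w)$$
has all its cyclic derivatives in $J_f$.

**Step 3: additivity on the intersection.** Let $\mathfrak c$ be the closed ideal of $\widehat{k\Delta}$ generated by $J$ and $K$. Then $J_f\subset\mathfrak c\subset\mathfrak m^3$. Define $\rho_0:\widehat{kQ}\to M_2(\widehat{k\Delta})$ by
$$u'\mapsto\sigma_1(u)E_{11},\qquad u''\mapsto\sigma_2(u)E_{22},\qquad c_l\mapsto e_lE_{21},\qquad p^\dagger\mapsto0 .$$
This representation is triangular, so $\operatorname{tr}\rho_0(w)=w_1+w_2$.

The three retractions $\sigma_i$ agree modulo $\mathfrak c$, and $\sigma_1(\omega_p^1)\in J$. Therefore $\rho_0\equiv\rho_3$ modulo $\mathfrak c$. Expanding to first order gives
$$\operatorname{tr}\rho_0(w)-\operatorname{tr}\rho_3(w)\sim\sum_{q\in Q_1}\operatorname{tr}\Big(\rho_3(\partial_qw)\big(\rho_0(q)-\rho_3(q)\big)\Big)$$
modulo the closure of $\mathfrak c^2$. Both factors on the right have entries in $\mathfrak c$. Hence
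$$w_3\sim w_1+w_2\quad\text{modulo the closure of }\mathfrak c^2.\tag{6.2}$$

Since $\mathfrak c^2\subset\mathfrak m^6$, the quartic part of $w_3$ is $2\gamma U$. Put
$$v=w_3-\gamma(2U+f).$$
By Lemma 4.2(2), the cyclic derivatives of $v$ lie in the closure of $\mathfrak mJ_f+J_f\mathfrak m$.

**Step 4: applying $\tau$.** The ideal $J$ is homogeneous. By Euler's identity, each of $w_1$, $w_2$ and $U$ is therefore equivalent under $\sim$ to an element of $J$. So by (6.2), $v+\gamma f$ is equivalent to an element of $\mathfrak c$.

Lemma 4.3 gives $\tau(\mathfrak c)\subset\widehat K$, and $\widehat K$ contains all commutators. Hence
$$\tau(v)\equiv-\gamma f\pmod{\widehat K}.\tag{6.3}$$

By Step 3, $dv$ is a convergent linear combination of terms
$$u_1\,(2\partial_pU+\partial_pf)\,u_2\,dq ,$$
where $u_1$ and $u_2$ are paths and at least one of them has positive length. We apply $\tau$ to the two summands separately.

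* The image of $u_1(\partial_pU)u_2\,dq$ has degree greater than $M$, by Lemma 4.3(4). Its coefficients therefore lie in $\mathfrak m^M\subset K^N$. Recall also that $M\ge\operatorname{ord}f$.
* The image of $u_1(\partial_pf)u_2\,dq$ has coefficients in $K^N$, by the chain rule and Lemma 4.3(3). Its terms have degree greater than $\operatorname{ord}f$, because the original terms have length greater than $2\operatorname{ord}f$.

So $d\tau(v)$ has coefficients in $\widehat{K^N}$, and all its terms have degree greater than $\operatorname{ord}f$.

By Euler's identity, the components of $\tau(v)$ of degree at most $\operatorname{ord}f$ are sums of commutators. Discard them, discard the components of degree greater than $M$, and take the even part. By (6.3), we obtain an even element $f_1\in R$ with
$$f_1\equiv-\gamma f\pmod K,\qquad\partial_{x_s}f_1\in K^N\ \text{ for all }s,\qquad f_1\in\mathfrak m^{\operatorname{ord}f+1}.$$
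If $\gamma\ne0$, then $f_1$ is deep and has larger order than $f$. This contradicts the choice of $f$. Hence $\gamma=0$. ∎

## 7. Proof of Theorem A

By Corollary 5.2 and Theorem 2.1, $\Lambda=H^0\Gamma$ for a dg algebra $\Gamma$ as in Theorem A, and assertion (1) holds. To prove (2), suppose that
$$\Lambda\cong\operatorname{Jac}(Q^\circ,W^\circ).$$
We allow loops and 2-cycles in $Q^\circ$, and quadratic terms in $W^\circ$.

After composing with an inner automorphism, we may assume that the isomorphism matches the vertex idempotents. Lift it to a continuous homomorphism $\varphi:\widehat{kQ^\circ}\to\widehat{k\widetilde Q}$. By the chain rule, the potential $W=\varphi(W^\circ)$ has all its cyclic derivatives in $\widehat{I(\widetilde\omega)}$.

Let $\widetilde\rho_1:\widehat{k\widetilde Q}\to\widehat{k\widetilde\Delta}$ be the lift of $\rho_1$, and let $\widetilde J$ be the closed Jacobian ideal of $\widetilde U$. By the chain rule and Lemma 4.2, the quartic part of $\widetilde\rho_1(W)$ is $\widetilde\gamma\,\widetilde U$ for some scalar $\widetilde\gamma$.

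**Claim: $\widetilde\gamma\ne0$.** Let $(Q^\bullet,W^\bullet)$ be the restriction of $(Q^\circ,W^\circ)$ to the vertices lying over the first layer. The composite $\widetilde\rho_1\varphi$ factors through a homomorphism
$$\theta:\widehat{kQ^\bullet}\to\widehat{k\widetilde\Delta},\qquad\text{with}\quad\theta(W^\bullet)=\widetilde\rho_1(W).$$
Divide $\Lambda$ by the idempotents of the second layer and use (5.1). This shows that $\theta$ induces an isomorphism $\operatorname{Jac}(Q^\bullet,W^\bullet)\cong\widehat{k\widetilde\Delta}/\widetilde J$. So the closed Jacobian ideal of $W^\bullet$ is $J^\bullet=\theta^{-1}(\widetilde J)$.

Since $\widetilde J\subset\mathfrak m^3$, the map $\theta$ is surjective. Jacobian ideals are compatible with continuous changes of variables, by the chain rule. We may therefore assume that $Q^\bullet$ consists of $\widetilde\Delta$ together with some extra arrows, and that $\theta$ fixes $\widetilde\Delta$ and kills the extra arrows.

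The linear parts of the cyclic derivatives of $W^\bullet$ then span exactly the space of extra arrows. It follows that the quadratic part of $W^\bullet$ involves only extra arrows. It also follows that the derivatives with respect to the extra arrows have linearly independent linear parts.

Each $\partial_p\widetilde U$ lies in $J^\bullet$. So, modulo the closure of $\mathfrak mJ^\bullet+J^\bullet\mathfrak m$, it is a linear combination of cyclic derivatives of $W^\bullet$. It has no linear part, so no derivative with respect to an extra arrow occurs in this combination. Applying $\theta$, we find that $\partial_p\widetilde U$ is a linear combination of cyclic derivatives of $\theta(W^\bullet)$ modulo $\mathfrak m^4$. Since $\partial_p\widetilde U$ is nonzero and cubic, $\theta(W^\bullet)$ has nonzero quartic part. This proves the claim.

Finally, project each cycle of $W$ from $\widetilde Q$ to $Q$, and let $w$ be the resulting potential. For an arrow $q$, the derivative $\partial_qw$ is the sum of the projections of the derivatives of $W$ with respect to the two lifts of $q$. Hence it lies in $\widehat{I(\omega)}$. The quartic part of $\rho_1(w)$ is $2\widetilde\gamma\,U\ne0$. This contradicts Proposition 6.1, so $\Lambda$ is not Jacobian. ∎
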